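\documentclass[11pt]{article}

\usepackage{amssymb,latexsym}
\usepackage{amsmath}

\title{On operator representations of star products\\
       which depend holomorphically on Planck's constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\im}{{\mathrm i}}
\newcommand{\eu}{{\mathrm e}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Op}{{\mathsf{Op}}}
\newcommand{\id}{{\mathsf{id}}}
\newcommand{\Cinf}{{\mathcal C}^\infty}
\newcommand{\cc}[1]{\overline{#1}}
\newcommand{\brac}[1]{\left\langle{#1}\right\rangle}
\newcommand{\Mt}{\widetilde M}
\newcommand{\Hil}{{\mathfrak H}}
\newcommand{\Sob}{{\mathcal H}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\Lan}{{\mathsf L}}
\newcommand{\mane}{{\mathfrak m}}
\newcommand{\speed}{{\mathfrak v}}
\newcommand{\eps}{\varepsilon}
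\newcommand{\starL}{\star_{\mathsf L}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ran}{\operatorname{ran}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newenvironment{proof}{\noindent{\sc Proof:}}{\hspace*{\fill}$\square$\par\medskip}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{Example}[lemma]{Example}
\newtheorem{Remark}[lemma]{Remark}
\newenvironment{example}{\begin{Example}\rm}{\end{Example}}
\newenvironment{remark}{\begin{Remark}\rm}{\end{Remark}}
\numberwithin{equation}{section}

\begin{document}

\maketitle

\begin{abstract}
  We determine the closed symplectic manifolds $(M,\omega)$ on which a star
  product can be represented by bounded operators on a fixed Hilbert space,
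  self-adjointly for $\hbar>0$, in such a way that a dense set of observables
  gives bounded holomorphic functions of $\hbar$ on sectors. This is possible
  if and only if $\omega$ is hyperbolic in the sense of Gromov, i.e.~has a
  bounded primitive on the universal cover. Already a Lipschitz dependence on
  $\log\hbar$, or a representation at suitable non-real values of $\hbar$,
  forces hyperbolicity. The optimal Lipschitz constant is shown to be
  $\sqrt{2c}$, where $c$ is Ma\~n\'e's critical value of the magnetic field
  $\omega$. On a manifold of negative curvature every Hermitian star product
  is equivalent to one with a holomorphic representation. The obstruction
  comes from the holonomy of quantized loops. The construction uses the lowest
  Landau level on the universal cover and a complex scaling along the
  Liouville flow.
\end{abstract}

\tableofcontents

\section*{Introduction}
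\addcontentsline{toc}{section}{\numberline{}Introduction}

A star product in the sense of {\sc Bayen} et al.~\cite{BFFLS78} is a power
series $f\star g=\sum_j\lambda^jC_j(f,g)$ in a formal parameter. To do quantum
mechanics with it one has to replace $\lambda$ by a number $\hbar$ and the
functions by operators. This is the convergence problem of deformation
quantization, see the survey of {\sc Waldmann} \cite{Wal19}. It has been
approached from two sides. In a number of examples the series converges on a
suitable space of functions, and then the product is holomorphic in $\hbar$.
On the other side, following {\sc Rieffel} \cite{Rie89} and {\sc Fedosov}
\cite{Fed96}, one looks for Hilbert space operators $\Op_\hbar(f)$ with
\[
  \Op_\hbar(f)\,\Op_\hbar(g)\sim\sum_j\hbar^j\,\Op_\hbar(C_j(f,g))
  \qquad(\hbar\to0).
\]
Here one has positivity and a spectral theory, but usually no regularity in
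$\hbar$ beyond the continuity of norms.

On cotangent bundles both sides meet. {\sc Bordemann, Neumaier, Pflaum} and
{\sc Waldmann} \cite{BNPW03} construct star products on $T^*Q$ for magnetic
fields $B=B_0+\lambda B_1+\cdots$. For $B=\lambda B_1$ with integral $B_1/2\pi$
they represent them, for all $\hbar>0$, on the sections of one line bundle.
These products are homogeneous: a change of $\hbar$ is the same as a rescaling
of the momenta, and polynomial observables give operators which are polynomial
in $\hbar$. The mechanism needs a global Liouville vector field. It is
therefore lost for non-exact $B_0$, and on every closed symplectic manifold.

Let us recall what is known in the closed case. Toeplitz quantization works for
a discrete set of values of $\hbar$ \cite{BMS94,Cha16,ILMM20}. By passing to
the universal cover, {\sc Klimek--Lesniewski} \cite{KL92} obtained a continuous
parameter for surfaces of higher genus, and {\sc Natsume--Nest--Peter}
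\cite{NNP03} did so whenever $\pi_2(M)=0$ and $\pi_1(M)$ is exact.
{\sc Hawkins} \cite{Haw08} proved that the parameter set of a second order
quantization of the sphere is never connected. He also pointed out that one
should ask for differentiability at all values of $\hbar$, and left this
question aside. For the torus, {\sc Haagerup} and {\sc R{\o}rdam} \cite{HR95}
realized all rotation algebras on one Hilbert space with generators which are
H\"older continuous of exponent $1/2$ in norm (see {\sc Gao} \cite{Gao18} for
higher dimensions). The derivative in $\hbar$ of Berezin's quantization of
quotients of the upper half plane was studied by {\sc R\u adulescu}
\cite{Rad98}. We know of no general criterion for the existence of operator
representations which are differentiable or holomorphic in $\hbar$.
\vspace{2mm}

In this article we give such a criterion. It turns out to be the condition
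which {\sc Gromov} \cite{Gro91} introduced in K\"ahler geometry.
\begin{quote}
  \emph{A closed symplectic manifold $(M,\omega)$ carries a star product with
  a self-adjoint operator representation depending holomorphically on $\hbar$,
  with bounds in a sector, if and only if $\omega$ has a bounded primitive on
  the universal cover.}
\end{quote}
The precise statements are in Section \ref{RepSec}. The same condition is
equivalent to the existence of a representation which is merely Lipschitz in
$\log\hbar$, and to the existence of one at non-real values of $\hbar$. The
least possible speed $\|\hbar\partial_\hbar\Op_\hbar(f)\|$, measured against
the Hamiltonian vector field of $f$, equals the least possible norm of a
primitive. Thus surfaces of higher genus, quotients of the complex ball and
their products can be quantized holomorphically. Tori and nilmanifolds cannot,
whichever star product and Hilbert space one chooses. Note that holomorphy
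refers here to the operators. We do not claim that the power series itself
converges.

Section \ref{FluxSec} contains the obstruction. We transport a localized state
around a contractible loop by a Schr\"odinger equation and compare the
resulting phases for two values of $\hbar$. The outcome is an isoperimetric
inequality for the flux of $\omega$. That such phases are given by the action
is a familiar idea (cf.~\cite{Wei89,CP22}); we need it for arbitrary, even
non-self-adjoint, representations.

In Section \ref{LandauSec} we use the polynomial observables on $T^*M$ in the
magnetic field $\omega$ itself, and reduce them to the lowest Landau level on
the universal cover. For integral values of $1/\hbar$ the spectral gap goes
back to {\sc Guillemin--Uribe} \cite{GU88}, and the Toeplitz calculus is due to
{\sc Ioos--Lu--Ma--Marinescu} \cite{ILMM20} and, for bounded geometry, to
{\sc Kordyukov} \cite{Kor21}; see also \cite{Cha16,Cha20}. Since we need real
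and complex values, we give an independent and rather short proof. In Section
\ref{ScalingSec} the Liouville flow of a bounded primitive takes over the role
of the homogeneity operator of \cite{BNPW03}. We continue this flow to complex
times, in the manner of the dilation analyticity of {\sc Aguilar--Combes}
\cite{AC71}, and obtain the holomorphic representation. Section \ref{ClassSec}
deals with the other equivalence classes of star products and with examples.
Two facts on bounded primitives are proved in Appendix \ref{PrimApp}.

\section{Preliminaries}
\label{PrelimSec}

Throughout, $(M,\omega)$ is a closed connected symplectic manifold of dimension
$2n>0$ and $\Mt$ is its universal cover. Tensor fields on $M$ are identified
with their lifts. Our conventions are $i_{X_f}\omega=df$ and
$\{f,g\}=\omega(X_f,X_g)=X_g(f)$. We fix an arbitrary Riemannian metric on $M$.
It defines the pointwise norms $|\cdot|$, the supremum norms $\|\cdot\|_\infty$,
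lengths, and the ${\mathcal C}^r$-norms $\|f\|_r$.

A closed real two-form on $M$ is \emph{hyperbolic} if it has a bounded
primitive on $\Mt$. This depends only on its cohomology class. Put
\begin{equation}
  \mane(\omega)=\inf\big\{\|\alpha\|_\infty \;\big|\;
  \alpha\in\Gamma^\infty(T^*\Mt)\mbox{ real},\ d\alpha=\omega\big\}
  \in(0,\infty].
\end{equation}
The number $c=\mane(\omega)^2/2$ is Ma\~n\'e's critical value, on the universal
cover, of the motion in the magnetic field $\omega$ (cf.~\cite{CFP10}).

By a \emph{contracted loop} at $x_0$ we mean a smooth map $u:[0,1]^2\to M$,
$(s,t)\mapsto u(s,t)$, which equals $x_0$ on the three sides $s=0$, $t=0$ and
$t=1$. We write $\gamma(t)=u(1,t)$, denote the length of $\gamma$ by $\ell(u)$,
and call $a(u)=\iint\omega(\partial_su,\partial_tu)\,ds\,dt$ the \emph{flux}.

We equip $M$ with a real analytic structure in which $\omega$ is analytic
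\cite{KL00}. By \cite{Gra58} there is an analytic embedding of $M$ into a
Euclidean space, and analytic tensor fields are dense among the smooth ones. A
tensor field on $\Mt$ is called \emph{uniformly analytic} if it extends to a
bounded holomorphic field on the universal cover of some tubular neighborhood
of $M$ in its complexification. All its derivatives are then bounded on $\Mt$.

\begin{lemma}
\label{PrimLem}
\begin{enumerate}
\item If a closed real analytic two-form has a primitive $\beta\in L^\infty$ on
      $\Mt$ in the sense of distributions, then for every $\eta>0$ it has a
      real, uniformly analytic primitive of norm at most
      $\|\beta\|_\infty+\eta$.
\item If $|a(u)|\le\sigma\,\ell(u)$ for all contracted loops $u$, then
      $\mane(\omega)\le\sigma$.
\end{enumerate}
\end{lemma}
Up to the value of the constant, the second part is known from
\cite{Sik01,Ked09}. A proof of the lemma is given in Appendix \ref{PrimApp}.

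\section{Operator representations}
\label{RepSec}

A \emph{star product} is an associative $\C[[\lambda]]$-bilinear product
$f\star g=\sum_{j\ge0}\lambda^jC_j(f,g)$ on $\Cinf(M)[[\lambda]]$ with unit $1$
and bidifferential $C_j$, such that $C_0(f,g)=fg$ and
$C_1(f,g)-C_1(g,f)=\im\{f,g\}$. It is \emph{Hermitian} if
$\cc{f\star g}=\cc g\star\cc f$, where $\cc\lambda=\lambda$.

\begin{definition}
\label{RepDef}
  Let $I\subset\C\setminus\{0\}$ be a bounded set accumulating at $0$. A
  \emph{representation of order $N$} of $\star$ over $I$ consists of Hilbert
  spaces $\Hil_\hbar\ne0$ and linear maps
  $\Op_\hbar:\Cinf(M)\to{\mathcal B}(\Hil_\hbar)$, $\hbar\in I$, with
  $\Op_\hbar(1)=\id$, such that for some constants $C$ and $r$
  \begin{gather}
    \label{RepOne}
    \|\Op_\hbar(f)\|\le C\|f\|_r,\qquad
    \|\Op_\hbar(f)^*-\Op_\hbar(\cc f)\|\le C|\hbar|\,\|f\|_r,\\
    \label{RepTwo}
    \Big\|\Op_\hbar(f)\Op_\hbar(g)-\sum_{j=0}^N\hbar^j\Op_\hbar(C_j(f,g))\Big\|
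    \le C|\hbar|^{N+1}\|f\|_r\|g\|_r .
  \end{gather}
  It has \emph{infinite order} if it has order $N$ for every $N$. It is a
  \emph{$^*$-representation} if $I\subset\R^+$ and
  $\Op_\hbar(f)^*=\Op_\hbar(\cc f)$. A \emph{family} is a $^*$-representation
  over an interval $(0,\hbar_0]$ on a Hilbert space which does not depend on
  $\hbar$.
\end{definition}
No irreducibility or trace condition is imposed. For a family we measure the
dependence on $\hbar$ by
\begin{equation}
  \speed(f)=\limsup_{\hbar,\hbar'\to0,\ \hbar\ne\hbar'}
  \frac{\|\Op_\hbar(f)-\Op_{\hbar'}(f)\|}{|\log(\hbar/\hbar')|},
  \qquad
  \speed(\Op)=\sup\big\{\speed(f)\;\big|\;f=\cc f,\ \|X_f\|_\infty\le1\big\}.
\end{equation}

\begin{definition}
  A family is \emph{Lipschitz} if $\speed(f_i)<\infty$ for the components of
  some embedding $(f_1,\ldots,f_d):M\to\R^d$. It is \emph{holomorphic} if, for
  all $f$ in a dense subspace of $\Cinf(M)$, the map $\hbar\mapsto\Op_\hbar(f)$
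  extends to a bounded holomorphic function on some sector
  $\{0<|\hbar|<\rho,\ |\arg\hbar|<\theta\}$, which may depend on $f$.
\end{definition}
A holomorphic family is Lipschitz. Indeed, the space of all $f$ which admit such
an extension is stable under conjugation by Schwarz reflection. Being dense, it
contains the components of an embedding, and Cauchy's estimate bounds
$\hbar\partial_\hbar\Op_\hbar(f)$ for each of them. Our main result is the
following.

\begin{theorem}
\label{MainTheo}
  For a closed connected symplectic manifold $(M,\omega)$ the following
  statements are equivalent.
  \begin{enumerate}
  \item The form $\omega$ is hyperbolic.
  \item Some Hermitian star product has a holomorphic family of infinite order.
  \item Some star product has a Lipschitz family of order two.
  \item Some Hermitian star product has a representation of order two over a
        sequence $\hbar_j\to0$ for which $\Im(1/\hbar_j)$ converges to a
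        non-zero real number.
  \end{enumerate}
  Moreover, $\speed(\Op)\ge\mane(\omega)$ for every family of order two of every
  star product. In the hyperbolic case $\mane(\omega)$ is the infimum of
  $\speed(\Op)$ over the families in {\rm(ii)}.
\end{theorem}
We have just seen that (ii) implies (iii). The implications from (iii) and (iv)
to (i) and the lower bound are Corollary \ref{NecCor}. The remaining assertions
follow from Theorems \ref{LandauTheo} and \ref{ScalingTheo}.

\section{Quantized loops and the flux inequality}
\label{FluxSec}

In this section $\star$ is any star product, and $\Op$ is a representation of
order two over a sequence $\hbar_j\to0$ such that $k_j=1/\hbar_j$ has bounded
imaginary part. We mostly drop the index $j$. The symbols $o(1)$ and $O(\hbar)$
refer to $j\to\infty$. With $C^-(f,g)=C_2(f,g)-C_2(g,f)$ we have
\begin{equation}
\label{Commutator}
  [\Op(f),\Op(g)]=\im\hbar\,\Op(\{f,g\})+\hbar^2\Op(C^-(f,g))+O(\hbar^3).
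\end{equation}
Let $H_t$, $t\in[0,1]$, be a real Hamiltonian with flow $\psi_t$. Its
\emph{propagator} is defined by
\[
  \partial_tU_t=-\im k\,\Op(H_t)\,U_t,\qquad U_0=\id .
\]
By (\ref{RepOne}) and the assumption on $k$, the imaginary part of $k\,\Op(H_t)$
is bounded. Hence $U_t$ and $U_t^{-1}$ are bounded uniformly in $j$. We first
record Egorov's theorem in this setting.

\begin{lemma}
\label{EgorovLem}
  For $f\in\Cinf(M)$ there are functions $f'_t$ with
  $\supp f'_t\subset\psi_t(\supp f)$ and
  \[
    U_t\,\Op(f)=\Op\big(f\circ\psi_t^{-1}+\hbar f'_t\big)\,U_t+O(\hbar^2).
  \]
  The estimate is uniform in $t$ and over compact smooth families of $H$ and $f$.
\end{lemma}
\begin{proof}
  For a smooth family of functions $g_t$, Eq.~(\ref{Commutator}) gives
  \[
    \partial_t\big(U_t^{-1}\Op(g_t)U_t\big)=U_t^{-1}\,
    \Op\big(\partial_tg_t-\{H_t,g_t\}+\im\hbar\,C^-(H_t,g_t)\big)\,U_t
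    +O(\hbar^2).
  \]
  Take $g_t=f\circ\psi_t^{-1}+\hbar f'_t$, where $f'_t$ solves the transport
  equation $\partial_tf'_t-\{H_t,f'_t\}=-\im C^-(H_t,f\circ\psi_t^{-1})$ with
  $f'_0=0$, and integrate.
\end{proof}

A bounded sequence of vectors $v=(v_j)$ is \emph{localized at} $x\in M$ if
$\Op(f)v-f(x)v\to0$ for all $f$. By (\ref{RepOne}) the convergence is uniform on
compact subsets of $\Cinf(M)$, and $\Op(f)^*v-\cc{f(x)}v\to0$ as well. By Lemma
\ref{EgorovLem} and its adjoint, both $U_tv$ and $(U_t^{-1})^*v$ are then
localized at $\psi_t(x)$, uniformly in $t$.

\begin{lemma}
\label{LocalLem}
  After passing to a subsequence, there is at every point of $M$ a localized
  sequence of unit vectors.
\end{lemma}
\begin{proof}
  The maps $\Op$ define a unital $^*$-homomorphism $\pi$ from $\Cinf(M)$ to the
  $C^*$-algebra of bounded sequences of operators modulo null sequences. A
  character of the commutative $C^*$-algebra generated by its image restricts
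  to the evaluation at some point $x$. Let $f_1,\ldots,f_d$ be the components of
  an embedding which maps $x$ to $0$. Then $\sum_i\pi(f_i)^*\pi(f_i)$ is not
  invertible. Thus along a subsequence there are unit vectors with
  $\Op(f_i)v\to0$ for all $i$. Since the $f_i$ generate the ideal of $x$, the
  sequence $v$ is localized at $x$. To reach any other point, apply a
  propagator and normalize.
\end{proof}

\begin{proposition}
\label{HolonomyProp}
  For every contracted loop $u$ at $x_0$ there are a real Hamiltonian $H_t$ and
  a number $\vartheta\in\C$, depending only on $u$ and $\star$, with the
  following properties. The flow of $H_t$ moves $x_0$ along $\gamma$, one has
  $H_t(\gamma(t))=0$, and for every sequence $v$ localized at $x_0$
  \begin{equation}
  \label{Holonomy}
    U_1v=\eu^{-\im k\,a(u)-\vartheta}\,v+o(1).
  \end{equation}
\end{proposition}
\begin{proof}
  Transport a symplectic frame at $x_0$ in the $s$-direction by a symplectic
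  connection. This gives frames along $u$ which are constant on the three sides
  $s=0$, $t=0$, $t=1$. Darboux charts can be chosen to depend smoothly on a
  frame. So we get a smooth family of symplectic embeddings $\Phi_{s,t}$ of a
  ball $B_\rho\subset\R^{2n}$, with $\Phi_{s,t}(0)=u(s,t)$, which is constant on
  the three sides. Let $H_{s,t}$ and $K_{s,t}$ be the Hamiltonians on
  $\Phi_{s,t}(B_\rho)$ which generate $\partial_t\Phi$ and $\partial_s\Phi$ and
  vanish at $u(s,t)$. We extend them to $M$ by means of a fixed cut-off function
  on $B_\rho$ which is $1$ on $B_{\rho/2}$. Then $H_{0,t}=0$ and
  $K_{s,0}=K_{s,1}=0$. Put
  \[
    F=\partial_sH-\partial_tK+\{H,K\}.
  \]
  From $\partial_s\partial_t(f\circ\Phi)=\partial_t\partial_s(f\circ\Phi)$ and
  the Jacobi identity we get $\{f,F\}=0$ on $\Phi_{s,t}(B_{\rho/2})$ for all
  $f$, so $F$ is constant there. Differentiating $H(u)=K(u)=0$ gives
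  $\partial_sH=-\{H,K\}=-\partial_tK$ at $u(s,t)$. Hence the constant is
  \begin{equation}
  \label{FluxDensity}
    F(u)=-\{H,K\}(u)=\omega(\partial_su,\partial_tu).
  \end{equation}

  Let $U_{s,t}$ be the propagator of $H_{s,\cdot}$ and put
  $Z=\partial_sU+\im k\,\Op(K)U$. Then $Z=0$ at $t=0$, and
  $Z=\partial_sU_{s,1}$ at $t=1$. By (\ref{Commutator}),
  \begin{equation}
  \label{ZEquation}
  \begin{split}
    \partial_tZ+\im k\,\Op(H)Z
    &=-\im k\,\Op(\partial_sH-\partial_tK)U-k^2[\Op(H),\Op(K)]U\\
    &=-\big(\im k\,\Op(F)+\Op(C^-(H,K))\big)U+O(\hbar).
  \end{split}
  \end{equation}
  Choose $\chi$ with support in $\Phi_{0,0}(B_{\rho/4})$ and $\chi(x_0)=1$, and
  let $w=\Op(\chi)v=v+o(1)$. By Lemma \ref{EgorovLem} we have
  $Uw=\Op(\chi_{s,t})Uv+O(\hbar^2)$, with $\chi_{s,t}$ affine in $\hbar$ and
  supported in $\Phi_{s,t}(B_{\rho/4})$. There $F-F(u)$ vanishes. As the $C_j$
  are local, (\ref{RepTwo}) yields $\Op(F)Uw=F(u)Uw+O(\hbar^2)$. Moreover, $Uw$
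  is localized at $u(s,t)$. So the right-hand side of (\ref{ZEquation}),
  applied to $w$, equals
  \[
    -\big(\im kF(u)+C^-(H,K)(u)\big)\,Uw+o(1),
  \]
  uniformly in $s$ and $t$. Duhamel's formula now gives
  \[
    \partial_sU_{s,1}w=-\Big(\int_0^1\big(\im kF(u)+C^-(H,K)(u)\big)\,dt\Big)
    \,U_{s,1}w+o(1).
  \]
  The real part of the integral is bounded, since $F$ is real and $\Im k$ is
  bounded. We integrate over $s$, using $U_{0,1}=\id$ and (\ref{FluxDensity}).
  This proves (\ref{Holonomy}) with $H_t=H_{1,t}$ and
  $\vartheta=\iint C^-(H,K)(u)\,ds\,dt$.
\end{proof}

Now let $\Op'$ be a second representation of order two of the same star
product, over a sequence $\hbar'_j=1/k'_j$ and on the same Hilbert spaces. Put
\[
  D(f)=k\,\big(\Op(f)-\Op'(f)\big).
\]
We call $\Op$ and $\Op'$ \emph{close} if $k-k'$ converges to some $\delta\in\C$
and $\|D(f)\|\le C\|f\|_r$ for some $C$ and $r$. They then have the same
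localized sequences. We call them \emph{$\Lambda$-close} if in addition, for all
$x\in M$ and $Y\in T_xM$, there is a real function $f$ with
\begin{equation}
\label{LambdaClose}
  X_f(x)=Y\qquad\mbox{and}\qquad\limsup\|D(f)\|\le\Lambda|Y|.
\end{equation}
Close representations are $\Lambda$-close for some finite $\Lambda$.

\begin{theorem}
\label{FluxTheo}
  Let $\Op$ and $\Op'$ be $\Lambda$-close, and let $u$ be a contracted loop.
  \begin{enumerate}
  \item If both are $^*$-representations, then
        $|\eu^{-\im\delta a(u)}-1|\le\Lambda\,\ell(u)$.
  \item If $\hbar'=\cc\hbar$ and $\Op'(f)=\Op(\cc f)^*$, then
        $|\Im\delta|\,|a(u)|\le\Lambda\,\ell(u)$.
  \end{enumerate}
\end{theorem}
\begin{proof}
  We first claim that for unit vectors $v,w$ localized at $x$ and for real $H$
  \begin{equation}
  \label{PointDer}
    \limsup|\brac{w,D(H)v}|\le\Lambda\,|X_H(x)|.
  \end{equation}
  Subtract the first order expansions of $\Op(f)\Op(g)$ and $\Op'(f)\Op'(g)$.
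  Since $\hbar-\hbar'=O(\hbar^2)$, we get
  \[
    D(fg)=D(f)\Op(g)+\Op'(f)D(g)+O(\hbar).
  \]
  Therefore $\brac{w,D(fg)v}\to0$ if $f$ and $g$ vanish at $x$. Also $D(1)=0$.
  Choose $f$ as in (\ref{LambdaClose}) for $Y=X_H(x)$. Up to a constant, $H-f$
  is a finite sum of products of two functions vanishing at $x$, and
  (\ref{PointDer}) follows.

  Let $H_t$ be as in Proposition \ref{HolonomyProp}, and let $U_t$, $U'_t$ be
  its propagators in the two representations. Take unit vectors $v$ localized
  at $x_0$ (Lemma \ref{LocalLem}) and put
  \[
    v_t=U_tv,\qquad w_t=({U'_t}^{-1})^*v,\qquad p(t)=\brac{w_t,v_t}.
  \]
  Then $p(0)=1$. The number $\vartheta$ is the same for both representations, so
  $p(1)\to\eu^{-\im\delta a(u)}$ by (\ref{Holonomy}). Furthermore,
  \[
    \dot p(t)=-\im\brac{w_t,\big(D(H_t)+(k-k')\Op'(H_t)\big)v_t}.
  \]
  This is bounded uniformly in $t$ and $j$. Both $v_t$ and $w_t$ are localized
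  at $\gamma(t)$, where $H_t$ vanishes and $X_{H_t}=\dot\gamma(t)$. Hence
  (\ref{PointDer}) gives, for every $t$,
  \[
    \limsup\frac{|\dot p(t)|}{\|v_t\|\,\|w_t\|}\le\Lambda\,|\dot\gamma(t)|.
  \]
  In case (i) the propagators are unitary, and Fatou's lemma yields
  $\limsup|p(1)-1|\le\Lambda\ell(u)$. In case (ii) we have
  ${U'_t}^{-1}=U_t^*$, since both solve the same differential equation. So
  $w_t=v_t$ and $p(t)=\|v_t\|^2$, which is bounded away from zero. Now Fatou's
  lemma yields $\limsup|\log p(1)|\le\Lambda\ell(u)$.
\end{proof}

For $^*$-representations closeness can be tested on finitely many functions.

\begin{lemma}
\label{CoordLem}
  Let $\Op$ and $\Op'$ be $^*$-representations such that $k-k'$ converges. If
  $D(f_i)$ is bounded for the components of an embedding
  $\mathbf f:M\to\R^d$, then they are close.
\end{lemma}
\begin{proof}
  Let $\zeta\in\R^d$ and $f=\zeta\cdot\mathbf f$. By (\ref{RepTwo}) there is an
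  exponent $r'$ such that
  \[
    \partial_s\Op(\eu^{\im sf})=\im\,\Op(f)\Op(\eu^{\im sf})
    +O\big(\hbar(1+|\zeta|)^{r'}\big),\qquad 0\le s\le1.
  \]
  As $\Op(f)$ is self-adjoint, it follows that
  $\Op(\eu^{\im f})=\eu^{\im\Op(f)}+O(\hbar(1+|\zeta|)^{r'})$, and the same
  holds for $\Op'$. The two exponentials differ by at most
  $\|\Op(f)-\Op'(f)\|\le C\hbar|\zeta|$. Thus $\|D(\eu^{\im\zeta\cdot\mathbf f})\|$
  is bounded by a polynomial in $|\zeta|$, uniformly in $j$. Extend functions
  from $\mathbf f(M)$ to compactly supported functions on $\R^d$ by a linear
  operator which is bounded in every ${\mathcal C}^r$-norm. Fourier inversion
  then proves the claim.
\end{proof}

\begin{corollary}
\label{NecCor}
  Each of the statements {\rm(iii)} and {\rm(iv)} of Theorem \ref{MainTheo}
  implies that $\omega$ is hyperbolic. Every family of order two satisfies
  $\speed(\Op)\ge\mane(\omega)$.
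\end{corollary}
\begin{proof}
  Given a Lipschitz family and $\delta>0$, consider it along $k_j=j+\delta$ and
  $k'_j=j$. Since $k\log(k/k')\to\delta$, we have
  $\limsup\|D(f)\|\le\delta\,\speed(f)$. By Lemma \ref{CoordLem} the two
  sequences are close. The differentials of the components of the embedding span
  all cotangent spaces. So the sequences are $\sigma\delta$-close, with a
  constant $\sigma$ independent of $\delta$. Theorem \ref{FluxTheo} gives
  $|\eu^{-\im\delta a(u)}-1|\le\sigma\delta\,\ell(u)$. For $\delta\to0$ we
  obtain $|a(u)|\le\sigma\ell(u)$, whence $\mane(\omega)\le\sigma$ by Lemma
  \ref{PrimLem}.

  If $\speed(\Op)$ is finite, the family is Lipschitz, and we may take any
  $\sigma>\speed(\Op)$. Indeed, given $Y\in T_xM$ and $\eta>0$, there is a real
  $f$ with $X_f(x)=Y$ and $\|X_f\|_\infty\le(1+\eta)|Y|$: multiply a linear
  function in a small chart by a logarithmic cut-off.

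  Finally assume (iv), with $\Im k\to y\ne0$. Since $\star$ is Hermitian,
  $\Op'(f)=\Op(\cc f)^*$ is a representation of $\star$ over $\cc\hbar_j$. By
  (\ref{RepOne}) it is close to $\Op$, with $\delta=2\im y$. Now apply Theorem
  \ref{FluxTheo} (ii) and Lemma \ref{PrimLem}.
\end{proof}

\section{The star product of the lowest Landau level}
\label{LandauSec}

From now on $\omega$ is hyperbolic, and $\alpha$ is a real, uniformly analytic
primitive on $\Mt$. Polar decomposition gives an analytic metric $G$ on $M$
which is compatible with $\omega$. We fix an analytic volume form $\mu$ and real
analytic vector fields $E_1,\ldots,E_d$ on $M$ with
$\sum_iE_i\otimes E_i=G^{-1}$. Such fields are obtained by normalizing any
finite analytic system which spans $TM$.

For a complex vector field $X$ on $M$ consider the operator
\begin{equation}
  \Pi_X=-\im\eps X+\eps^{-1}\alpha(X)
\end{equation}
on $\Cinf(\Mt)$, where $\eps^2=\hbar$. One has $\Pi_{fX}=f\Pi_X$ and
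\begin{equation}
\label{Relations}
  [\Pi_X,f]=-\im\eps X(f),\qquad
  [\Pi_X,\Pi_Y]=-\im\eps\,\Pi_{[X,Y]}-\im\,\omega(X,Y).
\end{equation}
Regard $\eps$ first as an indeterminate, and let $\D$ be the $\C[\eps]$-algebra
generated by $\Cinf(M)$ and the $\Pi_X$. It is filtered by the order in the
$\Pi_X$. Up to a rescaling of the momenta, $\D$ is the algebra of polynomial
observables on $T^*M$ in a magnetic field $B_0=\pm\omega$ of order zero. The
formal adjoint in $L^2=L^2(\Mt,\mu)$ defines an involution $\dagger$ of $\D$
with $\eps^\dagger=\eps$ and
$\Pi_X^\dagger=\Pi_{\cc X}-\im\eps\,\mathrm{div}_\mu\cc X$.

Let $\W$ be the algebra of sections, of finite degree, of the bundle of Weyl
algebras generated by $T_xM$ with $XY-YX=-\im\omega(X,Y)$. Represent $w\in\W$ by
symmetric tensors and let $w_{\mathbf i}$, $\mathbf i=(i_1,\ldots,i_l)$, be their
$G$-scalar products with $E_{i_1}\otimes\cdots\otimes E_{i_l}$. Put
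\[
  q(w)=\sum_{\mathbf i}w_{\mathbf i}\,\Pi_{\mathbf i},\qquad
  \Pi_{\mathbf i}=\Pi_{E_{i_1}}\cdots\Pi_{E_{i_l}}.
\]
The map $q:\W[\eps]\to\D$ is surjective by (\ref{Relations}) and induction on the
order, and injective as one sees from principal symbols. It identifies
$\D/\eps\D$ with the algebra $\W$. In terms of $q$, the product of $\D$ is given
by bidifferential operators. Their coefficients are polynomials in the
derivatives of finitely many analytic tensor fields on $M$, which do not involve
$\alpha$. Maps of this kind will be called \emph{differential}.

The \emph{Landau Hamiltonian} is the element
\begin{equation}
  \Lan=\frac12\sum_i\Pi_{E_i}^\dagger\Pi_{E_i}-\frac n2
\end{equation}
of $\D$. Its class $\Lan_0\in\W$ is the fiberwise number operator. Thus
$\W=\bigoplus_{m\in\Z}\W^{(m)}$, where $[\Lan_0,w]=mw$ on $\W^{(m)}$. Write
$E_i=a_i+a_i^*$ with annihilation operators $a_i\in\W^{(-1)}$ and creation
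operators $a_i^*\in\W^{(1)}$. Then
\begin{equation}
\label{Number}
  \Lan_0=\sum_ia_i^*a_i,\qquad
  \Lan_0(\Lan_0-1)=\sum_{i,j}(a_ia_j)^*(a_ia_j).
\end{equation}
By normal ordering, every $w\in\W$ can be written as
\begin{equation}
\label{NormalOrder}
  w=\sigma(w)+\sum_{m>0}w_m+\sum_iu_ia_i,\qquad
  \sigma(w)\in\Cinf(M),\quad w_m\in\W^{(m)},\quad u_i\in\W,
\end{equation}
where $\sigma(w)$, $w_m$ and $u_i$ depend on $w$ through analytic bundle maps.
\vspace{2mm}

Now we give $\eps$ numerical values. Fix $y\ge0$ and call $\eps\in\C$
\emph{admissible} if $|\Im\eps^{-2}|\le y$ and $\Re\eps^{-2}\ge1$. With $\eps$
also $-\eps$ and $\cc\eps$ are admissible. Put $\eps_1=(\Re\eps^{-2})^{-1/2}$,
and let $\Sob^s$ be the Sobolev space on $\Mt$ with the norm
\[
  \|u\|_{(s)}^2=\sum_{|\mathbf i|\le s}\|\Pi_{\mathbf i}(\eps_1)u\|^2 .
\]
For fixed $\eps$ this is equivalent to the usual norm, because all derivatives
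of $\alpha$ are bounded. The elliptic theory on manifolds of bounded geometry
\cite{Shu92} therefore applies. In particular, $\Lan$ is closed on $\Sob^2$, it
satisfies $\Lan(\eps)^*=\Lan(\cc\eps)$, and for real $\eps$ the domain of
$(\Lan+n+1)^{s/2}$ is $\Sob^s$. In the rest of this section all bounds are
uniform for small admissible $\eps$. Bounds which involve an element of $\D$
depend on it only through its order, its degree in $\eps$, and a
${\mathcal C}^r$-norm of its coefficients.

\begin{lemma}
\label{GapLem}
\begin{enumerate}
\item For $z$ on the circle $|z|=1/2$, and for any given negative integer $z$,
      the resolvent $(\Lan-z)^{-1}:\Sob^s\to\Sob^{s+2}$ exists and is bounded.
\item The Riesz projection $P$ for this circle satisfies $\Lan P=O(\eps)$ and
      $P-P^*=O(\eps)$. There is a bounded operator $S$ with $S\Lan=\id-P$.
\item For $D\in\D$ the operators $DP$ and $PD$ are bounded on $L^2$.
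\item For $f\in\Cinf(M)$ and real $\eps\to0$ one has
      $\liminf\|PfP\|\ge\|f\|_\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
  Let first $\eps$ be real and put $A=\Lan+n+1\ge1$. The element
  $\sum_{|\mathbf i|=s}\Pi_{\mathbf i}^\dagger\Pi_{\mathbf i}-(2A)^s$ has order
  at most $2s-1$. So its quadratic form is bounded by
  $C\|u\|_{(s)}\|u\|_{(s-1)}$. By induction on $s$, the norms $\|u\|_{(s)}$ and
  $\|A^{s/2}u\|$ are uniformly equivalent. Lift the identities (\ref{Number}) to
  $\D$ by means of $q(a_i)$ and $\dagger$. The errors lie in $\eps\D$ and have
  order at most $2$ and $4$. Hence
  \[
    \Lan\ge-C|\eps|A,\qquad \Lan(\Lan-1)\ge-C|\eps|A^2 .
  \]
  Thus the spectrum of $\Lan$ is contained in
  $[-C'|\eps|,C'|\eps|]\cup[1-C'|\eps|,\infty)$. This proves (i) and
  $\Lan P=O(\eps)$ for real $\eps$.

  In general we have
  $\Pi_X(\eps)=(\eps/\eps_1)\big(\Pi_X(\eps_1)+\im\eps_1\alpha(X)\Im\eps^{-2}\big)$
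  and $\eps/\eps_1=\pm1+O(\eps^2)$. Since $\alpha$ and its derivatives are
  bounded, elements of $\D$ of order $l$ are bounded from $\Sob^{s+l}$ to
  $\Sob^s$, and $\Lan(\eps)-\Lan(\eps_1)$ is $O(\eps)$ from $\Sob^{s+2}$ to
  $\Sob^s$. A Neumann series gives (i). It also shows that $P$ and $\Lan P$
  differ by $O(\eps)$ from their values at $\eps_1$. The operator $S$ is
  $\frac1{2\pi\im}\oint(\Lan-z)^{-1}z^{-1}dz$. This proves (ii).

  From $P=A^{-s}(AP)^s$ we see that $P:L^2\to\Sob^{2s}$ is bounded for every
  $s$. So $DP$ is bounded, and $PD$ is bounded by passing to adjoints.

  For (iv) let $x\in\Mt$, and choose coordinates $z$ centered at $x$ in which
  $G_x$ and $\omega_x$ are standard. Near $x$ we have
  $\alpha=\frac12i_z\omega_x+d\varphi+O(|z|^2)$ with a real function $\varphi$.
  Let $v$ be the normalized product of a cut-off function with
  $\exp\big(-(\im\varphi+|z|^2/4)/\eps^2\big)$. In the variable $z/\eps$ this is
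  the ground state of the flat Landau Hamiltonian, up to the gauge factor and
  the cut-off. Taylor expansion of the coefficients gives $\Lan v=O(\eps)$.
  Hence $Pv=v-S\Lan v=v+O(\eps)$, while $fv=f(x)v+O(\eps)$.
\end{proof}

Next we diagonalize the derivation $\T=[\Lan,\,\cdot\,]$ of $\D$ modulo a given
power $\eps^N$. It raises the order by at most one. So
$\prod_{|m|\le l}(\T-m)$ maps elements of order at most $l$ to $\eps$ times
elements of order at most $3l+1$. Iterating this $N$ times we find, for given
$l\ge1$, a polynomial $Q$ with integer roots such that $Q(\T)D\in\eps^N\D$ for
all $D$ of order at most $l$. By the Chinese remainder theorem there are
polynomials $p_m$, indexed by the roots of $Q$, with $\sum_mp_m=1$ and such that
$Q$ divides $(z-m)^\nu p_m$ for some $\nu$. Put $D^{(m)}=p_m(\T)D$. The maps
$D\mapsto D^{(m)}$ are differential, and
\begin{equation}
\label{Components}
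  D=\sum_mD^{(m)},\qquad(\T-m)^\nu D^{(m)}\in\eps^N\D .
\end{equation}
Modulo $\eps$, the element $D^{(m)}$ is the component of $D$ in $\W^{(m)}$.

\begin{lemma}
\label{SelectionLem}
  The following operators are $O(\eps^N)$:
  \begin{enumerate}
  \item $D^{(m)}P$ for $m<0$,
  \item $PD^{(m)}P$ for $m\ne0$,
  \item $(\id-P)D^{(0)}P$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  For an operator $Y=YP$ which maps $L^2$ into every $\Sob^s$ put
  $\T Y=\Lan Y-Y(\Lan P)$. Then $\T(DP)=(\T D)P$, and $\T$ commutes with left
  multiplication by $P$. By (\ref{Components}) and Lemma \ref{GapLem} (iii),
  each of the three operators $Y$ satisfies $(\T-m)^\nu Y=O(\eps^N)$, where
  $m=0$ in the last case. So it suffices to show $\|Y\|\le C\|(\T-m)Y\|$ in the
  following three situations, each of which is preserved by $\T$. If $m<0$, then
  \[
    Y=(\Lan-m)^{-1}\big((\T-m)Y+Y\Lan P\big).
  \]
  If $Y=PY$ and $m\ne0$, then $mY=(\Lan P)Y-Y(\Lan P)-(\T-m)Y$. If $PY=0$ and
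  $m=0$, then $Y=S(\T Y+Y\Lan P)$. In each case the terms containing $\Lan P$
  are $O(\eps)\|Y\|$ and can be absorbed.
\end{proof}

\begin{proposition}
\label{ToeplitzProp}
  There are differential maps $\sigma_j$ from the elements of $\D$ of order at
  most $l$ to $\Cinf(M)$, with $\sigma_0(D)=\sigma(D\bmod\eps)$, such that
  \[
    PDP=\sum_{j<N}\eps^j\,P\sigma_j(D)P+O(\eps^N).
  \]
\end{proposition}
\begin{proof}
  Decompose the class $w$ of $D$ in $\W$ according to (\ref{NormalOrder}). The
  equation
  \[
    D=\sigma(w)+\sum_{m>0}q(w_m)^{(m)}+\sum_iq(u_i)\,q(a_i)^{(-1)}+\eps D'
  \]
  defines an element $D'\in\D$ which depends differentially on $D$. Multiply by
  $P$ on both sides. The first sum becomes $O(\eps^N)$ by Lemma
  \ref{SelectionLem} (ii). So does the second, by Lemma \ref{SelectionLem} (i)
  and the boundedness of $Pq(u_i)$. Thus
  $PDP=P\sigma(w)P+\eps PD'P+O(\eps^N)$. Now repeat the argument with $D'$.
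\end{proof}

\begin{theorem}
\label{LandauTheo}
  There is a Hermitian star product $\starL$ on $(M,\omega)$, independent of
  $\alpha$, with the following properties.
  \begin{enumerate}
  \item For every $y\ge0$ there is $k_0$ such that the operators
        $T_\hbar(f)=Pf|_{\ran P}$ form a representation of infinite order of
        $\starL$ over the set of all $\hbar$ with $|\Im(1/\hbar)|\le y$ and
        $\Re(1/\hbar)\ge k_0$. For real $\hbar$ it is a $^*$-representation.
  \item The coefficients of all its bidifferential operators extend
        holomorphically to one complex neighborhood of $M$.
  \end{enumerate}
\end{theorem}
\begin{proof}
  By Lemma \ref{SelectionLem} we have $PgP=g^{(0)}P+O(\eps^N)$. Hence
  Proposition \ref{ToeplitzProp} yields
  \begin{equation}
  \label{ProductExp}
    PfPgP=Pfg^{(0)}P+O(\eps^N)=\sum_{j<N}\eps^j\,Pc_j(f,g)P+O(\eps^N).
  \end{equation}
  Here the $c_j$ are differential, $c_0(f,g)=fg$, and the remainder is bounded
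  by $C|\eps|^N\|f\|_r\|g\|_r$. By Lemma \ref{GapLem} (iv) the coefficients of an
  expansion $\sum\eps^jPf_jP$ are unique. So the $c_j$ do not depend on $N$.
  Since $\Lan$ and $P$ are unchanged under $\eps\mapsto-\eps$, the odd $c_j$
  vanish. Put $C_j=c_{2j}$. Uniqueness shows further that
  $f\starL g=\sum_j\lambda^jC_j(f,g)$ is associative, Hermitian and has the unit
  $1$. Statement (ii) and the independence of $\alpha$ hold because the $C_j$
  are differential in the above sense.

  Let us compute the first order commutator, taking $N\ge3$. By
  (\ref{Relations}),
  \[
    \T f\equiv-\im\eps\,\Pi_{\mathrm{grad}f}\bmod\eps^2,\qquad
    \T\,\Pi_{X_f}\equiv\im\,\Pi_{\mathrm{grad}f}\bmod\eps,
  \]
  where the gradient refers to $G$. So $\T$ annihilates $f+\eps\Pi_{X_f}$ modulo
  $\eps^2$. As $X_f$ has no component in $\W^{(0)}$, we conclude that
  $f^{(0)}\equiv f+\eps\Pi_{X_f}\bmod\eps^2$. Functions are central modulo
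  $\eps$. Therefore, modulo $\eps^3$,
  \[
    [f^{(0)},g^{(0)}]\equiv
    \im\eps^2X_g(f)-\im\eps^2X_f(g)-\im\eps^2\omega(X_f,X_g)
    =\im\eps^2\{f,g\}.
  \]
  By Lemma \ref{SelectionLem} we have
  $[PfP,PgP]=P[f^{(0)},g^{(0)}]P+O(\eps^N)$. Hence
  $C_1(f,g)-C_1(g,f)=\im\{f,g\}$, and $\starL$ is a star product.

  Choose $k_0$ so large that $P$ is defined, non-zero and uniformly bounded.
  Then (\ref{ProductExp}) is (\ref{RepTwo}); for $\hbar$ away from $0$ that
  estimate is trivial. For real $\hbar$ the projection $P$ is orthogonal. For
  complex $\hbar$ let $P_0$ be the orthogonal projection onto $\ran P$. Then
  $P_0-P=P_0(P^*-P)=O(\eps)$ and $(P-P_0)P=0$. Moreover,
  \begin{equation}
  \label{OffDiagonal}
    (\id-P)fP=O(\eps)
  \end{equation}
  by Lemma \ref{SelectionLem} (iii), since $f^{(0)}\equiv f\bmod\eps$. It follows
  that on $\ran P$
  \[
    T_\hbar(f)-P_0fP_0=(P-P_0)(\id-P)fP=O(\hbar).
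  \]
  The map $f\mapsto P_0fP_0$ preserves adjoints, so (\ref{RepOne}) holds.
\end{proof}
In particular, (i) implies (iv) in Theorem \ref{MainTheo}.

\section{Complex scaling along the Liouville flow}
\label{ScalingSec}

We now take $\mu=\omega^n/n!$ and write $\hbar=\eu^{-t}$. For real $t$ we denote
the operators of the last section by $\Lan_t$ and $P_t$. Define the Liouville
vector field $\xi$ on $\Mt$ by $i_\xi\omega=\alpha$. It is bounded, so its flow
$\phi_t$ is complete. Since $\alpha(\xi)=0$, we have
\[
  \phi_t^*\alpha=\eu^t\alpha,\qquad\phi_t^*\mu=\eu^{nt}\mu .
\]
Thus $V_tu=\eu^{nt/2}u\circ\phi_t$ is a unitary group on $L^2$. As $\xi$ is
uniformly analytic, its flow extends to small complex times, uniformly on $\Mt$.
Consequently, if a tensor field $\tau$ is uniformly analytic, then
$z\mapsto\phi_{-z}^*\tau$ extends to a bounded holomorphic function, on a disc
around $0$, with values in the bounded tensor fields. The radius of the disc
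depends only on $\xi$ and on the neighborhood to which $\tau$ extends. We write
\[
  \Sigma_\theta=\{t\in\C\;|\;\Re t>t_0-1,\ |\Im t|<\theta\},
\]
where $t_0$ is a fixed large number. In terms of $\hbar$ this is a sector.

\begin{lemma}
\label{ScalingLem}
  For some $\theta>0$ the projections $\widehat P_t=V_{-t}P_tV_t$ extend to a
  bounded holomorphic family of idempotents on $\Sigma_\theta$.
\end{lemma}
\begin{proof}
  Fix a real $t_1>t_0-1$ and let $t=t_1+z$, at first with real $z$. The
  quadratic form of $\Lan_t+n/2$ is
  $\frac12\eu^{-t}\int|du+\im\eu^t\alpha u|_G^2\,\mu$. We have
  \[
    (d+\im\eu^t\alpha)(u\circ\phi_z)=\phi_z^*\big(du+\im\eu^{t_1}\alpha u\big).
  \]
  Hence the form of $V_{-z}(\Lan_t+n/2)V_z$ is
  \begin{equation}
  \label{ScaledForm}
    h_z(u)=\frac12\,\eu^{-t_1-z}\int_{\Mt}(\phi_{-z}^*G^{-1})
    \big(du+\im\eu^{t_1}\alpha u,\ d\cc u-\im\eu^{t_1}\alpha\cc u\big)\,\mu .
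  \end{equation}
  The point is that the large vector potential $\eu^{t_1}\alpha$ does not depend
  on $z$. The right-hand side makes sense for small complex $z$, it is
  holomorphic in $z$, and
  \begin{equation}
  \label{FormBound}
    |h_z(u)-h_0(u)|\le C|z|\,\big(h_0(u)+\|u\|^2\big),
  \end{equation}
  with $C$ independent of $t_1$. Put $A=\Lan_{t_1}+n/2+1$. By (\ref{FormBound})
  and polarization, $h_z-h_0$ is the form of $A^{1/2}B_zA^{1/2}$, where $B_z$ is
  holomorphic in $z$ and $\|B_z\|\le2C|z|$. For $|\zeta|=1/2$ let
  $R=(\Lan_{t_1}-\zeta)^{-1}$. By Lemma \ref{GapLem} the operator
  $A^{1/2}RA^{1/2}$ is uniformly bounded. So there is a radius $\theta$,
  independent of $t_1$, such that for $|z|<\theta$ the resolvent at $\zeta$ of
  the operator defined by $h_z-n/2$ is
  \[
    R-RA^{1/2}B_z\big(\id+A^{1/2}RA^{1/2}B_z\big)^{-1}A^{1/2}R .
  \]
  It is holomorphic in $z$ and uniformly bounded. Integration over $\zeta$ gives
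  a holomorphic continuation of $V_{-z}P_{t_1+z}V_z$. Conjugating with the
  unitary $V_{t_1}$, we obtain a continuation of $\widehat P_t$ to the disc
  $|t-t_1|<\theta$, with the same bound. By the identity theorem these
  continuations agree on overlaps and are idempotent.
\end{proof}

\begin{theorem}
\label{ScalingTheo}
  For every real, uniformly analytic primitive $\alpha$ of $\omega$, the star
  product $\starL$ has a family $\Op$ of infinite order with the following
  properties.
  \begin{enumerate}
  \item For every real analytic function $f$, the map $\hbar\mapsto\Op_\hbar(f)$
        extends to a bounded holomorphic function on a sector.
  \item For real analytic $f$ and $g$ there is a sector in which
        $\Op_\hbar(f)\Op_\hbar(g)\sim\sum_j\hbar^j\Op_\hbar(C_j(f,g))$ holds to
        all orders in norm.
  \item One has $\speed(\Op)\le\|\alpha\|_\infty$.
  \end{enumerate}
\end{theorem}
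\begin{proof}
  We identify the ranges of the $\widehat P_t$ by {\sc Kato}'s transformation
  function \cite[Chap.~II, \S4.2]{Kat66}. This is the holomorphic solution of
  \[
    \partial_tW_t=[\widehat P'_t,\widehat P_t]\,W_t,\qquad W_{t_0}=\id .
  \]
  It is invertible and satisfies $\widehat P_tW_t=W_t\widehat P_{t_0}$. For real
  $t$ the commutator is skew-adjoint, so $W_t$ is unitary. After shrinking the
  half-strip, $\widehat P'_t$ is bounded by Cauchy's estimate. Integrating along
  vertical segments we see that $W_t$ and $W_t^{-1}$ are bounded there. Let
  $f_t=V_{-t}fV_t$, which is the multiplication by $f\circ\phi_{-t}$. On
  $\Hil=\ran\widehat P_{t_0}$ we define
  \begin{equation}
  \label{OpDef}
    \Op_\hbar(f)=W_t^{-1}\,\widehat P_t\,f_t\,\widehat P_t\,W_t,
    \qquad\hbar=\eu^{-t}.
  \end{equation}
  For real $t$ this is unitarily equivalent to $T_\hbar(f)$. By Theorem
  \ref{LandauTheo} it is a family of infinite order. If $f$ is analytic, then
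  $f_{t_1+z}=(\phi_{-z}^*f)\circ\phi_{-t_1}$ is bounded and holomorphic on some
  $\Sigma_\theta$. This proves (i).

  By Theorem \ref{LandauTheo} (ii), all $C_j(f,g)$ extend to one complex
  neighborhood of $M$. So there is a $\theta>0$ such that, for all $N$, the
  remainder $R_N$ in (\ref{RepTwo}) is bounded and holomorphic near the closure
  of a half-strip of width $\theta$. On the real axis it is $O(\eu^{-(N+1)t})$.
  The function
  \[
    R_N(t)\,\exp\big((N+1)(t+\im t^2/2\theta)\big)
  \]
  is therefore bounded on the boundary of the part $0\le\Im t\le\theta$, and it
  grows at most exponentially. By the Phragm\'en--Lindel\"of principle it is
  bounded. The lower half is treated in the same way. Thus
  $R_N=O(|\hbar|^{(N+1)/2})$ for $|\Im t|\le\theta/2$. Applying this to
  $R_{2N+1}$ gives $R_N=O(|\hbar|^{N+1})$, which is (ii).

  For (iii) let $t$ be real and $f$ smooth. Then $f_t$ is differentiable in
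  norm, and $\|\partial_tf_t\|=\|\xi(f)\|_\infty=\|\alpha(X_f)\|_\infty$. Since
  $\widehat P\widehat P'\widehat P=0$, differentiation of (\ref{OpDef}) gives
  \[
    \partial_t\Op_\hbar(f)=W^{-1}\widehat P\,\Big(\partial_tf_t
    +\widehat P'(\id-\widehat P)f_t+f_t(\id-\widehat P)\widehat P'\Big)
    \widehat P\,W .
  \]
  The last two terms contribute $O(\hbar^{1/2})$ by (\ref{OffDiagonal}) and its
  adjoint. Hence
  \[
    \|\hbar\partial_\hbar\Op_\hbar(f)\|\le
    \|\alpha\|_\infty\|X_f\|_\infty+O(\hbar^{1/2}),
  \]
  and (iii) follows.
\end{proof}
By Lemma \ref{PrimLem} we can choose $\|\alpha\|_\infty$ arbitrarily close to
$\mane(\omega)$. This completes the proof of Theorem \ref{MainTheo}.

\section{Equivalence classes and examples}
\label{ClassSec}

In \cite{BNPW03} all equivalence classes of star products on $T^*Q$ are reached
by adding a formal magnetic field. A similar device works here.

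\begin{theorem}
\label{ClassTheo}
  Assume that every class in $H^2(M,\R)$ is hyperbolic. By \cite{Gro91} this is
  the case if $M$ carries a metric of negative sectional curvature. Then every
  Hermitian star product on $(M,\omega)$ is equivalent to a Hermitian star
  product which has a holomorphic family of infinite order.
\end{theorem}
\begin{proof}
  Choose closed real analytic two-forms $B_1,\ldots,B_p$ whose classes form a
  basis of $H^2(M,\R)$, with uniformly analytic primitives $\beta_l$. For small
  $b\in\R^p$ the form $\omega_b=\omega+\sum_lb_lB_l$ is symplectic, with the
  primitive $\alpha+\sum_lb_l\beta_l$. The metric $G_b$ and the fields $E_i$ can
  be chosen analytic in $b$ as well, and we keep $\mu=\omega^n/n!$. Section
  \ref{LandauSec} applies uniformly in $b$. It gives Hermitian star products
  $\star_b$ for $\omega_b$ whose operators $C_j^b$ are analytic in $b$.
  Substituting a real formal series $b(\lambda)=\sum_{m\ge1}b^{(m)}\lambda^m$, we
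  obtain a Hermitian star product $\star_{b(\lambda)}$ for $\omega$.

  This product has a holomorphic family. By the Borel--Ritt theorem there is a
  holomorphic function $b(\hbar)$ on a sector, real for $\hbar>0$, with the
  asymptotic expansion $b(\lambda)$. By Taylor's formula in $b$, the operators
  $T_\hbar(f)$ formed with $b=b(\hbar)$ are a $^*$-representation of infinite
  order of $\star_{b(\lambda)}$. Conjugate them with the same group $V_t$ as
  before. In (\ref{ScaledForm}) one now has to replace $G$ by $G_{b(\hbar)}$ and
  $\eu^{t_1}\alpha$ by
  \[
    \eu^{t_1}\alpha+\sum_l\frac{b_l(\hbar)}{\hbar}\,\phi_{-z}^*\beta_l,
    \qquad\hbar=\eu^{-t_1-z}.
  \]
  The additional terms are holomorphic in $z$ and bounded uniformly in $t_1$.
  So (\ref{FormBound}) remains true, and with it the proofs of Lemma
  \ref{ScalingLem} and Theorem \ref{ScalingTheo} (i).

  It remains to see that the $\star_{b(\lambda)}$ exhaust the equivalence classes
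  of Hermitian star products. We use the usual inductive step of the
  classification \cite{BCG97,GR99}. Any two star products agree modulo
  $\lambda^2$ after an equivalence. If they agree modulo $\lambda^{m+1}$, $m\ge1$,
  then the antisymmetric part of the difference of their coefficients of
  $\lambda^{m+1}$ is $\im B(X_f,X_g)$ with a closed two-form $B$. If $B$ is exact,
  they agree modulo $\lambda^{m+2}$ after an equivalence which is the identity
  modulo $\lambda^m$. For Hermitian products $B$ is real, and so is the symmetric
  part of the difference. The equivalences can then be chosen to commute with
  conjugation.

  Now replace $b^{(m)}$ by $b^{(m)}+b'$. Since $C_0^b$ does not depend on $b$,
  the product is unchanged modulo $\lambda^{m+1}$. The coefficient of
  $\lambda^{m+1}$ changes by the derivative of $C_1^b$ at $b=0$ in the direction
  $b'$. The corresponding change of the commutator is $\im$ times the derivative
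  of the Poisson bracket of $\omega_b$, that is $-\im\sum_lb'_lB_l(X_f,X_g)$. So
  at each step $b^{(m)}$ can be chosen such that $B$ becomes exact. The
  composition of the successive equivalences converges $\lambda$-adically.
\end{proof}

\begin{example}
  Let $M$ be a closed surface of curvature $-1$ and $\omega$ its area form. On
  the upper half plane the primitive $dx/y$ has norm one, and large discs show
  that this is optimal. So $\mane(\omega)=1$. Every Hermitian star product is
  equivalent to one with a holomorphic family. The infimum of the speed over
  all families of order two is exactly $1$. Theorem \ref{ClassTheo} also covers
  compact quotients of the complex ball. Theorem \ref{MainTheo} applies moreover
  to products of hyperbolic manifolds and to their closed symplectic
  submanifolds.
\end{example}

\begin{example}
  A hyperbolic symplectic form vanishes on all spheres and tori, and the
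  fundamental group of the manifold is not amenable \cite{Ked09}. Hence no star
  product on a torus, a nilmanifold or a solvmanifold has a Lipschitz family of
  order two, although the rotation algebras exist for all real $\hbar$. Theorem
  \ref{FluxTheo} gives more precise information. On the flat torus $\R^2/\Z^2$
  a circle of area $\pi/\delta$ has length $2\pi\delta^{-1/2}$. So two
  $^*$-representations with $k-k'\to\delta>0$ can be $\Lambda$-close only if
  $\Lambda\ge\sqrt\delta/\pi$. Thus the exponent $1/2$ of \cite{HR95} cannot be
  improved by using another star product, or by allowing errors of order
  $\hbar^3$ in the relations.
\end{example}

\begin{remark}
  In Theorem \ref{MainTheo} (iii) the order two cannot be replaced by one. By
  \cite{HR95}, Weyl ordering gives a family of infinite order on the two-torus
  with $\|\Op_\hbar(f)-\Op_{\hbar'}(f)\|\le C|\hbar-\hbar'|^{1/2}\|f\|_r$. Keep it
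  at the integral values of $k=1/\hbar$ and interpolate linearly in $k$. The
  difference $d(f)$ of two consecutive values is $O(\hbar)$, so the new family is
  Lipschitz. Interpolation with the weight $s$ adds the term $-s(1-s)d(f)d(g)$
  to the product, which is $O(\hbar^2)$. So the new family still has order one.
\end{remark}

\appendix
\section{Bounded primitives}
\label{PrimApp}

Here we prove Lemma \ref{PrimLem}.
\vspace{2mm}

(i) Let $B=d\beta$ be the given form. We may replace the Riemannian metric by a
${\mathcal C}^0$-close analytic one, since this changes norms by a factor close
to $1$. Let $\Delta$ be the Hodge Laplacian. By the Weitzenb\"ock formula and
semigroup domination, $\eu^{-t\Delta}$ acts on bounded forms on $\Mt$ with norm at
most $\eu^{ct}$, for some $c>0$. It commutes with $d$ and with the lifting of
forms from $M$. The subordinated semigroup
\[
  R_s=\eu^{-s\sqrt{\Delta+c}}=\frac{s}{2\sqrt\pi}\int_0^\infty
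  t^{-3/2}\,\eu^{-s^2/4t}\,\eu^{-t(\Delta+c)}\,dt
\]
therefore has norm at most $1$. The form $R_s\beta$ is a bounded solution of the
elliptic system $(\partial_s^2-\Delta-c)R_s\beta=0$ on $(0,\infty)\times\Mt$, whose
coefficients are analytic and invariant under deck transformations. The
interior analytic estimates of {\sc Morrey--Nirenberg} \cite{MN57} show that
$R_s\beta$ is uniformly analytic for each $s>0$.

Its differential is the lift of the analytic form $R_sB$ on $M$. The form
$B-\eu^{s\sqrt c}R_sB$ is closed and has no harmonic part. It tends to $0$ in
$\Cinf$ as $s\to0$. With the Green operator $\mathsf G$ of $M$ put
\[
  \beta_s=\eu^{s\sqrt c}R_s\beta+d^*\mathsf G\big(B-\eu^{s\sqrt c}R_sB\big).
\]
The second term is analytic on $M$ by elliptic regularity, and it tends to zero
uniformly. So $\beta_s$ is a uniformly analytic primitive of $B$ with
$\limsup_{s\to0}\|\beta_s\|_\infty\le\|\beta\|_\infty$. We may take its real part.
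\vspace{2mm}

(ii) Contracted loops of length zero show that $\omega$ vanishes on $\pi_2(M)$.
Hence $\omega=d\alpha_0$ on $\Mt$. By Stokes' theorem
$|\int_\gamma\alpha_0|\le\sigma\,\mathrm{length}(\gamma)$ for all piecewise smooth
loops $\gamma$ in $\Mt$. Fix $x_0\in\Mt$ and put
\[
  h(x)=\inf\Big(\sigma\,\mathrm{length}(\gamma)-\int_\gamma\alpha_0\Big),
\]
where $\gamma$ runs through the paths from $x_0$ to $x$. Closing these paths by a
fixed one shows that $h(x)$ is finite. For every path $\gamma$ from $x$ to $x'$
we have
$h(x')-h(x)+\int_\gamma\alpha_0\le\sigma\,\mathrm{length}(\gamma)$. So $h$ is
locally Lipschitz, and $|\alpha_0+dh|\le\sigma$ almost everywhere. Now apply (i)
to the primitive $\alpha_0+dh$.

\end{document}
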